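# Translation of Quantum Turing Machines into Exact Quantum Circuits of Size $O(T\log^{3/2}T)$

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that $T$ steps of any multitape Quantum Turing Machine (QTM) are reproduced exactly by a uniform quantum circuit with $O(T\log^{3/2}T)$ gates, depth $O(T)$ and $O(T)$ qubits. The heads may be in superposition, all ancillas return to zero, and four fixed gates suffice. The translations of Yao, Nishimura–Ozawa and Molina–Watrous use quadratically many gates. Our bound is within a factor $\sqrt{\log T}$ of the Pippenger–Fischer bound for classical machines. In the other direction, one fixed QTM runs every circuit of $s$ gates in $O(s\log s)$ steps. The two models are therefore exactly equivalent at quasi-linear cost, for Deutsch–Jozsa as for every other algorithm.

## 1 Introduction

Corrente [1] shows the equivalence of circuits and QTMs for the Deutsch and Deutsch–Jozsa algorithms. His machines hold the whole register in one cell, never move their head, and have the function $f$ in their transition table. Here we treat all algorithms, keep the alphabet fixed, and ask how much an exact translation costs.

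The hard direction goes from machines to circuits. Classically, one keeps a window around the head at every length scale and recentres it at fixed times. A reversible version of this procedure retains a record of the recentrings. The record reveals where the head has been, so different paths of a QTM no longer interfere. Copying the result and running backwards does not help, because the result is a quantum state.

We put the window itself in a superposition that varies slowly with the head position. If the window is about $c$ times wider than necessary, its position can be erased at the price of a known factor $1-O(1/c^2)$ in amplitude. A recursion then pays this factor once per length scale, however often the scale is used. There are $O(\log T)$ scales, so $c\approx\sqrt{\log T}$ suffices, and each scale costs $O(cT)$ gates.

## 2 Related works

QTMs are due to Deutsch [2] and Bernstein and Vazirani [3]. Yao [4] simulated $T$ steps with $O(T^2)$ gates. Nishimura and Ozawa covered multitape machines [5] and proved exact equivalence with circuit families over finite gate sets [6]. Molina and Watrous [7] obtained depth $O(T)$, still with $O(T^2)$ gates. We know of no better published size bound, even for one tape and bounded error. For deterministic machines, Pippenger and Fischer [8], building on [9], obtained size $O(T\log T)$.

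Our hierarchy of windows comes from [8][9]. We also use block encodings [10], linear combinations of unitaries [11], oblivious amplitude amplification [12] and Feynman's clock [13]. Recursive amplification with a small loss per level appears in [14], and [15] gives a general method for composing subroutines of different costs. The quadratic loss of a smooth partition of unity is familiar from the IMS localization formula [16]. The new parts are the exact window lemma of Section 5 and its use in Section 6. The converse in Section 7 adapts the classical divide-and-conquer evaluation of circuits [17]; see [18] for the related universal quantum circuits.

## 3 The translation problem

A $k$-tape QTM $M$ has a finite state set $Q$, a finite alphabet $\Gamma$ with a blank symbol, and amplitudes

$$\delta:Q\times\Gamma^k\times Q\times\Gamma^k\times\{-1,0,1\}^k\to\mathbb C .$$

A configuration consists of a state, $k$ head positions in $\mathbb Z$, and tapes with finitely many non-blank cells. The amplitudes define the step operator $U$ on superpositions of configurations. We assume only that $M$ is well formed, that is, $U^\dagger U=I$. Constants in $O(\cdot)$ may depend on $M$.

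A circuit stores the state, $N$ cells of each tape, and the head positions in binary modulo $N$. Here $N$ is a power of two and the blank is coded by zeros. Our subroutines preserve the span of valid codes of states and symbols, and we work inside this span.

**Theorem 1.** *For every well-formed $k$-tape QTM there is a gate $G$ with the following property. For $T\ge2$ and $0\le t\le T$, some circuit of NOT, Toffoli, controlled-Hadamard and controlled-$G$ gates maps*

$$|\psi\rangle|0\rangle\;\longmapsto\;(U^t|\psi\rangle)|0\rangle \tag{1}$$

*for every superposition $\psi$ of configurations with heads and non-blank cells in $[-T,T]$. It has $O(T\log^{3/2}T)$ gates, depth $O(T)$ and $O(T)$ qubits. It is computable in time polynomial in $T$, and $N$ does not depend on $t$.*

The proof occupies Sections 4–6.

A *scratch* qubit starts in $0$ and returns to $0$ whatever the other qubits hold. Scratch qubits can be reused, and we omit them from formulas. With them our gates give CNOT, $H$, $G$, $Z$, the sign $-1$, and controlled versions of all gates at constant cost. To control a circuit on $w$ qubits, we first copy the control bit $w$ times along a tree. This adds $O(w)$ gates and qubits and $O(\log w)$ depth, and otherwise changes the costs by constant factors. All four gates will be their own inverses.

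## 4 Starting with a gate for a single step

Let $X$ be a circuit. Let $\Pi$ and $\Pi'$ project onto the value zero of designated qubits at its input and output. We call $B=\Pi'X\Pi$ the *block* of $X$, and the qubits tested at the output its *flags*. Usually $\Pi=\Pi'$, and we regard $B$ as an operator on the remaining qubits. When $X$ prepares a state, $\Pi$ also tests the target register. We use two standard operations.

*Tripling.* Put $R=2\Pi-I$ and $R'=2\Pi'-I$. Expanding the product gives

$$\Pi'\,(-XRX^\dagger R'X)\,\Pi=3B-4BB^\dagger B. \tag{2}$$

The reflections take a number of gates linear in the number of tested qubits.

*Combination.* Let $X_1,X_2$ have blocks $B_1,B_2$, and let $u,v$ be integer multiples of $2^{-m}$ with $|u|+|v|\le1$. Apply Hadamard gates to $m$ new flags. On the first $|u|2^m$ of their values apply $\operatorname{sgn}(u)X_1$, on the next $|v|2^m$ apply $\operatorname{sgn}(v)X_2$, and on the rest flip one more flag. Apply the Hadamard gates again. The block is $uB_1+vB_2$, and the comparisons take $O(m)$ gates.

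**Lemma 1.** *Fix an integer $\nu\ge1$. Suppose $X$ has block $2^{-\nu}A$, where $A^\dagger A=\Pi$. Then $O(1)$ triplings and combinations give a circuit that acts exactly as $A$ on the range of $\Pi$.*

*Proof.* Tripling sends $\alpha A$ to $(3\alpha-4\alpha^3)A$. If $\alpha\le1/4$ is a power of two, then

$$\tfrac34(3\alpha-4\alpha^3)+(3\alpha^2-\tfrac14)\alpha=2\alpha$$

is an admissible combination. Double in this way until $\alpha=1/2$, then triple once. The block is now $A$. Since $A$ preserves norms, no amplitude lies outside the block. ∎

We now define $G$. Take a direction register of $2k$ qubits, in which $01,10,11$ code the moves $-1,0,1$. For a state $q$ and scanned symbols $\mathbf a\in\Gamma^k$, put

$$J|q,\mathbf a\rangle=|q,\mathbf a\rangle|0\rangle,\qquad V|q,\mathbf a\rangle=\sum_{q',\mathbf a',\mathbf d}\delta(q,\mathbf a,q',\mathbf a',\mathbf d)\,|q',\mathbf a'\rangle|\mathbf d\rangle .$$

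Applying $U^\dagger U=I$ to configurations that differ only in $q$ and $\mathbf a$ shows that $V$ is an isometry. Its range is orthogonal to that of $J$, so $(J-V)^\dagger(J-V)=2I$. Hence

$$G=I-(J-V)(J-V)^\dagger \tag{3}$$

is a reflection with $GJ=V$. It acts as the identity on invalid codes.

Let the *control* consist of the state and a constant number of further qubits. A *scan gate* is a constant-size circuit applied to the control and the scanned cells. A *move* shifts one head by one cell, possibly conditioned on the control and on the cells scanned by other heads.

Apply $G$ as a scan gate, move the heads as the direction register says, and apply $H^{\otimes2k}$ to that register. With the direction qubits as flags, the block is $2^{-k}U$. Lemma 1 is purely algebraic, so it applies here. It gives a unitary $W$, a product of $O(1)$ scan gates and moves, with

$$W(|\psi\rangle|0\rangle)=(U|\psi\rangle)|0\rangle. \tag{4}$$

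Finally add a *clock tape* with one bit per cell, making $\kappa=k+1$ tapes. Let $F$ apply $W$ if the scanned clock bit is $1$, and then move the clock head one cell right in either case. This is again a product of $O(1)$ scan gates and moves. Let $\rho\ge1$ be the number of moves in it. The same product defines a unitary $F_n$ when every tape is a loop of $n$ cells.

## 5 Running a short tape inside a long one

The following vectors will describe the superposition of windows. The label $\lambda$ in $|\lambda\rangle\in\mathbb C^{\ell}$ names a window and is taken modulo $\ell$.

**Lemma 2.** *Let $c\ge4$ be a power of two and let $\ell\ge4$. There are unit vectors $\chi_s\in\mathbb C^\ell\otimes\mathbb C^{25}$, for $s\in\mathbb Z_{c\ell}$, such that:*

1. *their coordinates are nonnegative integer multiples of $c^{-2}$;*
2. *if $s=cw+r$ with $0\le r<c$, then $\chi_s$ involves only the labels $w$ and $w+1$;*
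3. *$\langle\chi_s|\chi_{s+1}\rangle$ has the same value $\gamma$ for all $s$.*

*We can have $\gamma\ge1-8/c^2$. Alternatively, we can have $\gamma=1/2$.*

*Proof.* We rotate from one label to the next in $c$ equal angles, and repair the rounding errors in extra coordinates. Split $\mathbb C^{25}$ into one coordinate $*$ and six four-dimensional coordinate spaces $E_0,\dots,E_3,E'_0,E'_1$. Put $K=c^2-3$ and

$$g_s=\Big\lfloor K\cos\frac{\pi r}{2c}\Big\rfloor|w,*\rangle+\Big\lfloor K\sin\frac{\pi r}{2c}\Big\rfloor|w+1,*\rangle,\qquad h=\Big\lceil K^2\cos\frac{\pi}{2c}\Big\rceil .$$

Without rounding, consecutive vectors would have inner product $K^2\cos(\pi/2c)$, also when $r=c-1$. Rounding lowers this by at most $2\sqrt2K$. So $d_s=h-\langle g_s|g_{s+1}\rangle$ is an integer in $[0,3K+1]$.

By Lagrange's four-square theorem, choose vectors with nonnegative integer coordinates

$$z_s\in|w+1\rangle\otimes E_{s\bmod4},\qquad y_s\in|w\rangle\otimes E'_{s\bmod2},$$

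such that $\|z_s\|^2=d_s$ and $\|y_s\|^2=c^4-\|g_s\|^2-d_{s-1}-d_s$. The last number is positive because $c^4=K^2+6K+9$. Define

$$\chi_s=c^{-2}(g_s+z_{s-1}+z_s+y_s). \tag{5}$$

The four summands are orthogonal, so $\chi_s$ is a unit vector. The label of $z_{s-1}$ is $w$ or $w+1$, so properties 1 and 2 hold. Moreover,

$$\langle\chi_s|\chi_{s+1}\rangle=\frac{\langle g_s|g_{s+1}\rangle+d_s}{c^4}=\frac h{c^4}\ge\Big(1-\frac3{c^2}\Big)^2\Big(1-\frac{\pi^2}{8c^2}\Big)\ge1-\frac8{c^2}.$$

For $\gamma=1/2$, take $z_s=(1,1,0,0)$ in the same space as before, and put $\chi_s=(z_{s-1}+z_s)/2$. ∎

**Lemma 3 (window lemma).** *Let $c\ge4$, $D$ and $N$ be powers of two, let $n=4cD$, and suppose $n\le N\le8n$. Let $p$ be a Laurent polynomial whose exponents have absolute value at most $D/\rho$. Let $X$ have block $p(F_n)$. For either choice of $\gamma$ in Lemma 2, there is a circuit that calls $X$ once and has block*

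$$\gamma^{\kappa}\,p(F_N). \tag{6}$$

*It adds $\operatorname{poly}(c)$ flags, $O(N)+\operatorname{poly}(c)$ gates and scratch qubits, and depth $O(\log N)+\operatorname{poly}(c)$.*

*Proof.* Use Lemma 2 with $\ell=N/(cD)$, which lies between $4$ and $32$. Window $\lambda$ consists of the $n$ cells $\lambda cD+[-2cD,2cD)$ modulo $N$. For a head position $x$, define modulo $N/D$

$$\operatorname{in}(x)=2\Big\lfloor\frac{x}{2D}\Big\rfloor+1,\qquad \operatorname{out}(x)=2\Big\lfloor\frac{x+D}{2D}\Big\rfloor .$$

If $\operatorname{in}(x)=s$ and $y$ is within distance $D$ of $x$, then $y\in[(s-2)D,(s+2)D)$. Therefore

$$\operatorname{out}(y)=\operatorname{in}(x)\pm1. \tag{7}$$

Give each tape ten new flag qubits to hold a vector $\chi_s$. The circuit has five stages.

1. On each tape, with head position $x$, prepare $\chi_{\operatorname{in}(x)}$.
2. Controlled on its label $\lambda$, rotate each tape so that window $\lambda$ occupies the cells $[0,n)$. Adjust the head position accordingly.
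3. Apply $X$ to the control, these cells, and the low $\log_2 n$ bits of the head positions.
4. Undo the rotations.
5. On each tape, with new head position $y$, apply the inverse of the preparation of $\chi_{\operatorname{out}(y)}$.

Only stage 3 touches the flags of $X$. To compute the block we may therefore replace $X$ by $p(F_n)$.

Fix initial head positions. By property 2, each label $\lambda$ that occurs has its window centre within $(c+1)D$ of the head. Every term of $p(F)$ makes at most $D$ moves, and $(c+2)D<2cD$. So no head reaches an end of its window, and $p(F_n)$ acts as $p(F_N)$ does. Since $p(F_N)$ commutes with the rotations, stages 2–4 apply $p(F_N)$ for every occurring choice of labels. They leave the vectors $\chi_{\operatorname{in}(x)}$ unchanged.

Stage 5 and the test of the flags multiply each transition amplitude by one factor $\langle\chi_{\operatorname{out}(y)}|\chi_{\operatorname{in}(x)}\rangle$ per tape. By (7), every such factor equals $\gamma$. This proves (6).

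It remains to build the stages. For a preparation, apply Hadamard gates to the ten target qubits, with value $i$, and to a counter with value $b\in[0,c^2)$. Flip a flag if $b\ge c^2\chi_s(i)$, and apply Hadamard gates to the counter again. With the counter among the flags, the block prepares $2^{-5}\chi_s$. The index $s$ depends only on the top $\log_2(N/D)\le\log_2(32c)$ bits of the head position. The comparison is thus a table of $\operatorname{poly}(c)$ entries. Lemma 1 makes the preparation exact, and its flags are added to ours.

For each of the at most $32$ labels, the rotation is a fixed permutation of $N$ cells. It is a product of two layers of disjoint swaps, so its controlled version has size $O(N)$ and depth $O(\log N)$. The adjustment of the head position changes at most five bits. ∎

## 6 Generalizing from one step to $T$ steps

**Parameters.** Put $\sigma=2^{-8\kappa}$, and let $L$ be least with $3^L\ge64T/\sigma^2$. Then $3^L=O(T)$. For $0\le j\le L$ let

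- $D_j$ be the least power of two that is at least $\rho3^j$;
- $c_j$ be the least power of two that is at least $4\min\{j+1,\;L-j+1,\;\sqrt L\}$;
- $n_j=4c_jD_j$.

We have $D_{j+1}/D_j\in\{2,4\}$ and $c_{j+1}/c_j\in\{\frac12,1,2\}$, so $n_j\le n_{j+1}\le8n_j$. Also $n_0=O(1)$. We take $N=n_L=16D_L=O(T)$.

Let $\gamma_j\ge1-8/c_j^2$ be given by Lemma 2. Since $1-x\ge e^{-2x}$ on $[0,\frac12]$,

$$\prod_{j<L}\gamma_j^\kappa\ge\exp\Big(-16\kappa\sum_{j<L}c_j^{-2}\Big)\ge\exp\Big(-\kappa\Big(\frac{\pi^2}3+1\Big)\Big)\ge\sigma. \tag{8}$$

**The induction.** Define real Laurent polynomials by

$$p_0(z)=\frac{z-z^{-1}}2,\qquad p_{j+1}=3\gamma_j^\kappa p_j+4(\gamma_j^\kappa p_j)^3. \tag{9}$$

The exponents of $p_j$ lie in $[-3^j,3^j]$, and $p_j(z^{-1})=-p_j(z)$. We construct circuits $X_j$ with blocks $p_j(F_{n_j})$.

On loops of length $n_0$, every scan gate and move has a constant-size circuit, obtained by treating each choice of head positions separately. A combination of $F_{n_0}$ and $F_{n_0}^{-1}$ gives $X_0$.

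Given $X_j$, Lemma 3 produces the block $B=\gamma_j^\kappa p_j(F_{n_{j+1}})$. Here $B^\dagger=-B$. By (2), tripling gives $3B+4B^3=p_{j+1}(F_{n_{j+1}})$. This circuit is $X_{j+1}$.

Since $c_j\le8(j+1)$, the circuit $X_j$ has $\operatorname{poly}(j+1)$ flags. Its size and depth satisfy

$$\operatorname{size}(X_{j+1})\le3\operatorname{size}(X_j)+O(c_j3^j)+\operatorname{poly}(j+1),$$

$$\operatorname{depth}(X_{j+1})\le3\operatorname{depth}(X_j)+\operatorname{poly}(j+1).$$

The series $\sum_j3^{-j}\operatorname{poly}(j+1)$ converges, and $c_j\le8\sqrt L$. Hence

$$\operatorname{size}(X_L)=O\Big(3^L\sum_{j<L}c_j\Big)=O(T\log^{3/2}T),\qquad\operatorname{depth}(X_L)=O(T). \tag{10}$$

Reusing scratch qubits, $X_L$ needs $O(T)$ qubits.

**Two properties of $p_L$.** On the unit circle $p_0$ has the form $\mathrm{i}y$ with $y\in[-1,1]$. Recursion (9) preserves this form, because $y\mapsto3y-4y^3$ maps $[-1,1]$ into itself. So

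$$|p_L(z)|\le1\quad\text{for }|z|=1. \tag{11}$$

Next, $p_j(1)=0$, $p_0'(1)=1$ and $p_{j+1}'(1)=3\gamma_j^\kappa p_j'(1)$. This is where each loss is paid only once. Write $p_L(z)=\sum_{i=1}^{3^L}a_i(z^i-z^{-i})$. By (8),

$$2\sum_i i\,a_i=p_L'(1)\ge\sigma3^L. \tag{12}$$

**Extracting $W^t$.** Let $P$ be the power of two in $[3^L,2\cdot3^L)$. Write $1$ in the clock cells $0,\dots,t-1$, and put the clock head in uniform superposition over $[-P,0)$. Apply $X_L$. Then erase the $t$ marks and apply the inverse of the preparation of the uniform superposition over $[t,t+P)$. Count all clock qubits as flags. These additions cost $O(T)$ gates.

Since $N\ge16P$, no contribution arises from going around the clock loop. The power $F_N^i$ takes the first interval into the second for exactly $i-t$ starting positions when $t<i\le3^L$, and for none when $i\le t$. On each such passage the head crosses every mark once, so $W^t$ is applied to the other tapes. The block is therefore $\alpha W^t$, where

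$$\alpha=\frac1P\sum_{i>t}(i-t)a_i=\frac1P\Big(\sum_i i\,a_i-\sum_i\min(i,t)\,a_i\Big). \tag{13}$$

Let $S$ be the right shift on $\ell^2(\mathbb Z)$. Counting pairs of positions again gives

$$\sum_i\min(i,t)\,a_i=\big\langle\mathbf 1_{[0,t)},\;p_L(S)\,\mathbf 1_{[-P,0)}\big\rangle .$$

By (11), this has absolute value at most $\sqrt{tP}$. From (12) and the choice of $L$,

$$\alpha\ge\frac\sigma4-\sqrt{\frac tP}\ge\frac\sigma8. \tag{14}$$

Also $\alpha\le1$, because $\alpha W^t$ is a block of a unitary.

**Making the result exact.** Lemma 1 needs a power of two in place of $\alpha$. We obtain one by adding a very small correction.

The coefficients of $p_j$ are integer multiples of $2^{-\beta_j}$, where $\beta_0=1$ and $\beta_{j+1}=3(\beta_j+4\kappa\log_2c_j)$. Thus $\beta_L=O(3^L)$, and $\alpha$ is a dyadic rational with $O(T)$ bits.

Repeat the induction with every $\gamma_j=1/2$. The costs (10) still hold. By (9), the coefficient of $z^{3^j}$ is now $2^{-m_j}$, where $m_0=1$ and $m_{j+1}=3m_j+3\kappa-2$. Put $m=m_L=O(T)$. Use the same marks, start the clock head at $0$, and test that it ends at $3^L$. This second circuit has block $2^{-m}W^t$.

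Let $u$ be the largest integer multiple of $2^{-m-1}$ with $u\alpha\le\sigma/16$, and put $v=2^m(\sigma/16-u\alpha)$. Since $\sigma/8\le\alpha\le1$, both lie in $[0,\frac12]$. Both are dyadic with $O(T)$ bits. The combination of our two circuits has block

$$(u\alpha+v2^{-m})\,W^t=2^{-8\kappa-4}\,W^t. \tag{15}$$

The exponent is a constant. Lemma 1 therefore gives $W^t$ exactly, with all flags back at zero, within a constant factor of the size, depth and width found above.

Under $W^t$, heads that start in $[-T,T]$ stay within $(\rho+1)T<N/2$ of the origin. The loops thus behave as infinite tapes, and (4) gives (1). The vectors (5), the polynomials (9) and the weights $u,v$ are all computable in time polynomial in $T$. This proves Theorem 1. ∎

**Corollary.** *Let $2\le m\le T$. If the heads and non-blank cells stay in $[-m,m]$ for $T$ steps, those steps have an exact circuit with $O(T\log^{3/2}m)$ gates, depth $O(T)$ and $O(m)$ qubits.*

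*Proof.* Concatenate $\lceil T/m\rceil$ circuits from Theorem 1 with $m$ in place of $T$. They share one encoding and can reuse their ancillas. ∎

## 7 Back from circuits to one machine, and the Deutsch–Jozsa algorithm

**Theorem 2.** *For every finite gate set there is a well-formed three-tape QTM with the following property. Every circuit $C$ with $s\ge2$ gates and no idle qubit has a classical program of length $O(s\log s)$, computable in polynomial time. With this program on its first tape and $|\psi\rangle$ on its second, the machine produces exactly $C|\psi\rangle$ in $O(s\log s)$ steps.*

*Proof.* Let $r$ be the largest arity of a gate. The state consists of $r$ qubits. Tapes 2 and 3 hold one qubit per cell, with $0$ as the blank. Each program symbol is one of these instructions:

- move head 2 or head 3 by one cell;
- swap the scanned cell of tape 2 with that of tape 3, or with a state qubit;
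- apply a gate of the set to the state qubits, or do nothing.

In each step the machine executes the scanned instruction and moves the program head right. This is a controlled unitary followed by a shift, so the machine is well formed.

Suppose the at most $rs$ qubits used by a list of $s$ gates form an initial segment of tape 2. A single gate takes $O(1)$ instructions. Otherwise split the list into two halves and treat them in order.

For each half, sweep the segment twice. The first sweep transfers the qubits used by that half to tape 3, and the second appends the others. Swap the result back to tape 2, run the half recursively, and undo the rearrangement. The rearrangements take $O(s)$ instructions, so the total length is $O(s\log s)$. The state and tape 3 end at zero, and no head position depends on $\psi$. ∎

This order is optimal for a fixed programmable machine whose gates can produce a swap. Indeed, $s$ swaps realize all $s!$ permutations of $s$ qubits, while a machine reads only $O(t)$ program symbols in $t$ steps.

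For the Deutsch–Jozsa algorithm [19], in the one-query form [20] used in [1], let $f:\{0,1\}^n\to\{0,1\}$ and let $U_f$ have $s\ge2$ gates. Each layer of Hadamard gates is one sweep of tape 2. The machine therefore decides with certainty whether $f$ is constant or balanced in $O(n+s\log s)$ steps. Its alphabet and transition table depend on neither $n$ nor $f$, whereas the machine of [1] has $2^{n+1}+1$ symbols and a table for each $f$.

## Conclusions

QTMs and quantum circuits translate into each other exactly with polylogarithmic overhead. From machines to circuits, the size falls from $O(T^2)$ to $O(T\log^{3/2}T)$, while depth and width remain linear. The earlier circuits can be generated in logarithmic space; for ours we have shown polynomial time.

The exponent $3/2$ comes from keeping $\sum_jc_j^{-2}$ bounded over $L$ scales, which by Hölder's inequality forces $\sum_jc_j=\Omega(L^{3/2})$. This limits our recursion, but it is not a lower bound for circuits. Whether size $O(T\log T)$ is possible remains open.
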